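# LINK COMPLEMENTS, TANGLES AND SHORT CERTIFICATES

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Given a triangulated compact 3-manifold whose boundary consists of tori, the problem of deciding whether it embeds in $S^3$ is shown to be NP-complete. Hardness was known, and membership in NP is proved here. If the manifold has a Dehn filling homeomorphic to $S^3$, then it has one whose slopes have polynomially many digits. Any such filling has a certificate of polynomial size.

Consequently, deciding whether a 4-tangle embeds in the unknot is in NP. The same holds for tangles with any number of four-ended holes.

## 1. Introduction.

Let $t$ be a 4-tangle. One would like to know whether $t$ can be completed to a diagram of the unknot, and how complicated the completion must be. D. Krebes [Kr99] found an obstruction in the determinants of the two closures of $t$. D. Ruberman [Ru00] explained it by passing to 2-fold branched covers, where the question becomes whether a 3-manifold with torus boundary embeds in $S^3$. J. Przytycki, D. Silver and S. Williams [PSW05] constructed further invariants of a 3-manifold or tangle that persist in every manifold or link containing it. Such invariants can rule an embedding out, but they cannot confirm one.

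W. Jaco and E. Sedgwick [JS03] gave an algorithm that recognizes knot complements. J. Matoušek, Sedgwick, M. Tancer and U. Wagner [MSTW18] proved that embeddability in $S^3$ is decidable for all compact 3-manifolds. Their time bound exceeds a tower of exponentials, and they raised the question of membership in NP. A. de Mesmay, Y. Rieck, Sedgwick and Tancer [MRST20] then proved that the problem is NP-hard, even when the boundary consists of tori.

We determine the complexity in that case: **recognizing link complements is NP-complete** (Theorem 2.2). Boundary components of higher genus, and hence $2n$-tangles with $n>2$, are not treated.

There are two difficulties. The known method finds one short meridian, fills it and starts again [JRS09], [MSTW18], so that the bounds compound. In Sections 3 and 4 we instead return, after each filling, to pieces whose size is controlled by hyperbolic volume. The losses then add. Recursion over exceptional fillings of geometric pieces has been used by Rieck and Y. Yamashita [RY16], and M. Schmalian [Sm25] has shown that one can decide whether one manifold is a filling of another. The polynomial bound is what is new here.

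The second difficulty is that a slope with polynomially many digits can require a layered solid torus with exponentially many tetrahedra. The NP certificates for $S^3$ of S. Ivanov [Iv08] and S. Schleimer [Sc11] therefore do not apply directly. In Section 5 we remove these solid tori without writing them out. The last section returns to tangles.

## 2. Embedding toral manifolds.

Manifolds are compact, orientable and, unless we say otherwise, connected. A triangulation is a collection of tetrahedra with faces glued in pairs. The letters $c, C$ denote universal positive constants, which may change from line to line, and $\mathrm{poly}(n)$ denotes a universal polynomial. For an input of size $n$, an integer is *small* if its absolute value is at most $2^{\mathrm{poly}(n)}$. A vector or matrix is small if its entries are.

**Definition 2.1.** A 3-manifold is *toral* if every boundary component is a torus. A *framing* is a choice of basis for $H_1$ of each boundary torus. For a triangulated manifold the bases are given by edge loops, and the *size* is the number of tetrahedra plus the total length of these loops. We write $M(s)$ for the Dehn filling along slopes $s=(s_i)$.

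**Theorem 2.2.** *Deciding whether a triangulated toral 3-manifold embeds in $S^3$ is NP-complete.*

It follows from the next two results.

**Theorem 2.3.** *If a framed toral manifold of size $n$ has a filling homeomorphic to $S^3$, then it has one along small slopes.*

**Theorem 2.4.** *Given a framed, triangulated toral manifold $M$ and slopes $s$ written in binary, deciding whether $M(s)\cong S^3$ is in NP.*

**Proof of Theorem 2.2.** By Fox's re-embedding theorem [Fo48], $M$ embeds in $S^3$ if and only if some filling of $M$ is $S^3$. A framing of polynomial size can be found in polynomial time. A certificate consists of the slopes from Theorem 2.3 together with the certificate from Theorem 2.4. Hardness is proved in [MRST20]. ∎

Both of the remaining proofs use the crushing procedure of Jaco and Rubinstein, which we review (see [JR03], [Bu14]). Let $S$ be a normal 2-sphere in a triangulated toral manifold $X$. A quadrilateral of $S$ misses two opposite edges of its tetrahedron. For each of these edges, pair the two faces that contain it. Delete every tetrahedron containing a quadrilateral, and reglue the others by following the pairings through the deleted ones.

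**Crushing Theorem.** *The result triangulates a manifold $X'$, possibly empty or disconnected, with the same triangulated boundary as $X$. Relative to this boundary, $X$ is the connected sum of the components of $X'$ and copies of $S^1\times S^2$, $\mathbb{RP}^3$ and $L(3,1)$.*

A normal sphere is *nontrivial* if it is not a vertex link. It then contains a quadrilateral, so crushing reduces the number of tetrahedra. A triangulated manifold without nontrivial normal spheres is irreducible.

## 3. Block decompositions.

For a toral manifold $X$, let $\mathrm{vol}\,X$ be the total volume of the hyperbolic pieces of its prime summands. It is proportional to the relative simplicial volume. Hence it is at most $Cn$ if $X$ has $n$ tetrahedra, and a proper map $Y\to X$ of degree $d$ gives $\mathrm{vol}\,Y\ge d\cdot\mathrm{vol}\,X$.

Each cusp of a hyperbolic manifold $H$ has a horospherical torus on which the shortest essential curve has length 1. These tori bound cusp neighborhoods with disjoint interiors, and each has area between $\sqrt3/2$ and $2\,\mathrm{vol}\,H$. We write $|x|$ for the length of a real homology class on such a torus, and $L(x)=|x|/\sqrt{\mathrm{area}}$ for its normalized length.

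**Definition 3.1.** A *block* is one of the following framed manifolds:

- a solid torus, framed by a meridian and a longitude;
- the product $\Pi$ of a pair of pants and a circle, each torus framed by the fiber and a boundary curve of the pants;
- a cusped hyperbolic manifold, each torus framed by a shortest class and a shortest class independent of it.

A *block decomposition* of a framed toral manifold $X$ expresses $X$ as a connected sum of manifolds, each made by gluing blocks in the pattern of a tree. Its *matrices* are the gluing matrices and the changes of framing on $\partial X$. The *cost* of $A\in GL_2(\mathbb Z)$ is $1+\log\max|A_{ij}|$. The cost of the decomposition is the sum of the costs of its matrices.

**Proposition 3.2.** *Let $X$ be a framed toral manifold of size $n$ that embeds in $S^3$, and let $0<\eta\le c/(1+\mathrm{vol}\,X)$. Then $X$ has a block decomposition of cost $\mathrm{poly}(n)$ whose hyperbolic blocks have total volume at most $(1+C\eta)\,\mathrm{vol}\,X$ and contain no closed geodesic shorter than $c\eta$.*

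We use three known facts about a finite-volume hyperbolic manifold $H$. The constants $\lambda_0,\ell_0>0$ are universal.

**(H1)** [HK08] Let $x_i$ be real classes on some of the cusps, with $\lambda=\sum L(x_i)^{-2}\le\lambda_0$. Then $H$ has a hyperbolic structure with generalized Dehn surgery coefficients $x_i$, complete at the other cusps and varying smoothly with the $x_i$. Its volume is at most $\mathrm{vol}\,H-c\lambda$. A coefficient $s/\theta$, with $s$ primitive, gives the filling along $s$ with cone angle $2\pi\theta$.

**(H2)** [HK08], [FPS22] Let $\Sigma\subset H$ be a union of closed geodesics of total length $\ell\le\ell_0$. Then $H-\Sigma$ is hyperbolic, of volume at most $\mathrm{vol}\,H+C\ell$, and the meridians $r_i$ of $\Sigma$ satisfy $\sum L(r_i)^{-2}\le C\ell$. A closed geodesic of length $\ell'\le\ell_0$ in $H-\Sigma$ is isotopic in $H$ to a closed geodesic, not in $\Sigma$, of length at most $C\ell'$.

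**(H3)** Suppose that $\mathrm{vol}\,H\le V$ and that no closed geodesic is shorter than $\eta<1$. Then the compact core of $H$ has a triangulation with at most $CV/\eta^3$ tetrahedra, in which each integral boundary class $x$ is represented by an edge loop of length at most $C|x|/\eta$. This is the bilipschitz triangulation theorem for manifolds of bounded geometry [Bo20], applied after truncating the cusps and rescaling by $1/\eta$.

The next lemma bounds slopes in terms of a presentation. It is related to M. White's diameter bound [Wh01] (see also [AL12]). The use of volumes to distinguish components of a representation variety goes back to A. Reznikov [Re96].

**Lemma 3.3.** *Let $s=(s_i)$ be slopes on all cusps of $H$, with $\sum L(s_i)^{-2}\le\lambda_0/2$. If $\pi_1H(s)$ has a presentation with $g$ generators and relators of length at most $d\ge2$, then $L(s_i)\le(2d)^{Cg}$ for every $i$.*

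**Proof.** Fix $i$. Replace $s_i$ by $s_i/\theta$, for $1\le\theta\le L(s_i)\sqrt{\lambda_0/2}$. By (H1) we obtain a smooth family of cone structures on the closed manifold $H(s)$. By Schläfli's formula their volume strictly decreases with $\theta$.

When $\theta$ is an integer, the holonomy kills $s_i$. It then defines a representation of $\pi_1H(s)$ in $SO^+(3,1)$, whose volume is that of the cone structure. The volume of a representation of a closed 3-manifold group is locally constant [Re96], [BCG07]. These representations therefore lie in distinct connected components of the representation variety.

The variety of representations in $SO(3,1)$ is defined in $\mathbb R^{16g}$ by equations of degree at most $d$. By Milnor's bound [Mi64] it has at most $(2d)^{16g}$ components. This bounds the number of integers $\theta$ in our range. ∎

**Lemma 3.4.** *Let $X\subset S^3$ be a framed toral manifold of size $n$, irreducible and with nonempty incompressible boundary. Its JSJ tori can be framed, and its JSJ pieces triangulated with $\mathrm{poly}(n)$ tetrahedra, so that every framing class on every piece is an edge loop of small length.*

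**Proof.** By [Mj05], the JSJ tori form a normal surface $T$ with $w\le2^{Cn^2}$ normal discs. We retriangulate its parallelity bundle, as in [La21].

The surface $T$ cuts the simplices into cells. All but $O(n)$ of these are products between parallel normal discs, arcs or points. Thicken the cells to handles. The product handles form an $I$-bundle. The remainder contains $\partial X$, has a triangulation with $O(n)$ tetrahedra, and meets the bundle along its vertical boundary in $O(n)$ rectangles.

The horizontal boundary of the bundle lies in copies of $T$ and has $O(n)$ boundary curves. Thus the base $B$ has $O(n)$ boundary edges, and its components have total complexity $O(n)$. None of them is closed, since no piece is an $I$-bundle.

Using a spanning tree of the old cell structure, cut $B$ into discs along $O(n)$ disjoint arcs of length $O(w)$. Triangulate the discs without new vertices, running each diagonal alongside the boundary. This gives $O(n)$ triangles, with edges of length $O(nw)$ in the old structure. Subdivide the prisms over them.

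Frame each torus of $T$ by two loops of length $O(w)$ in its old structure. On either side they cross the new edges $\mathrm{poly}(n,w)$ times. Hence they are homotopic to edge loops of small length. ∎

**Proof of Proposition 3.2.** Crush nontrivial normal spheres until none remain. Since $X$ embeds in $S^3$, every closed summand is $S^3$ and can be discarded. We may therefore treat each remaining summand separately and assume that $X$ is irreducible with nonempty boundary.

If $X$ is a solid torus, its meridian generates the kernel of $H_1\partial X\to H_1X$ and is small by Cramer's rule. If $X$ is $T^2\times I$, the matrix relating its two framings is small for the same reason, and $X$ is the union of $\Pi$ and a solid torus. Otherwise apply Lemma 3.4. It suffices to decompose each framed piece $E$.

*Seifert pieces.* Since $E$ embeds in $S^3$, it has a planar base and at most two exceptional fibers [Bd06]. Write a least-weight essential annulus as a sum of fundamental surfaces. The summands are incompressible and boundary-incompressible, and none has positive Euler characteristic [Ma07, Theorem 4.1.36]. One of them is therefore an essential annulus or Möbius band. Its boundary is a fiber, so the fiber $f$ is small on one boundary torus. If there are other boundary tori, each injects in $H_1E$, and Cramer's rule shows that $f$ is small on all of them.

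Filling every boundary torus along $f$ gives a manifold whose first homology has torsion subgroup $\bigoplus\mathbb Z/p_i$, where the $p_i$ are the exceptional multiplicities. So the $p_i$ are small.

Choose small classes $d_j$ dual to $f$ on the boundary tori. Choose classes $c_i$ around the exceptional fibers so that the meridians are $p_ic_i+q_if$ with $0<q_i<p_i$. With suitable orientations,
$$\sum d_j+\sum c_i=ef\quad\text{in }H_1E$$
for some integer $e$. Multiplying by $\prod p_i$ eliminates the $c_i$. Since $f$ has infinite order, Cramer's rule shows that $e$ is small. These data express $E$ as a chain of copies of $\Pi$, with solid tori attached, by small matrices.

*Hyperbolic pieces.* The closed geodesics of $E$ shorter than $\eta$ have disjoint Margulis tubes of definite volume. Their total length is therefore at most $C\eta\,\mathrm{vol}\,E$. Let $H$ be their complement. If the constant in the bound on $\eta$ is small enough, then (H2) gives the required bounds on the volume and the geodesics of $H$. It also shows that the meridians satisfy $\sum L(r_i)^{-2}\le\lambda_0/4$.

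The manifold $H$ has $k\le Cn$ cusps, and every nonzero integral class on a cusp has $L\ge c/\sqrt n$. Let $a,b$ be the given framing of a torus of $\partial E$. Only $\mathrm{poly}(n)$ of the slopes $a+jb$ can have $L^{-2}>\lambda_0/4k$. So on each such torus there are two values of $j$, of size $\mathrm{poly}(n)$, for which $L(a+jb)^{-2}\le\lambda_0/4k$.

Fill $H$ along the $r_i$ and along one of these two slopes on each torus of $\partial E$. The result is a filling of $E$ along loops of small length. Its group has $\mathrm{poly}(n)$ generators and relators of small length. By Lemma 3.3, all the slopes used have small length in $H$.

Using both values of $j$, we find that $a$, $b$ and the $r_i$ have small length. Hence they have small coordinates in the framing of the block $H$. Thus $E$ is the union of $H$ and solid tori, with small matrices. ∎

## 4. Small fillings.

Call a slope $s$ on a hyperbolic block *short* if $|s|\le7$. By the $2\pi$ theorem [BH96], filling some cusps along slopes that are not short gives an irreducible manifold with infinite fundamental group and incompressible boundary.

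**Lemma 4.1.** *There is a universal $\delta\in(0,1)$ such that $\mathrm{vol}\,H(s)\le\mathrm{vol}\,H-\delta$ whenever $s$ is a short slope on one cusp of $H$.*

**Proof.** We have $L(s)\le8$. Let $m$ be the least positive integer with $mL(s)\ge\lambda_0^{-1/2}$. Then $mL(s)\le\lambda_0^{-1/2}+8$. By (H1), the coefficient $ms$ gives a hyperbolic orbifold of volume at most $\mathrm{vol}\,H-\delta$, for a universal $\delta$. A manifold covering this orbifold with degree $d$ maps onto $H(s)$ with degree $d$, and the inequality follows. ∎

Put
$$T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad R=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad E(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix}.$$
A *word* is a product of constant matrices in $GL_2(\mathbb Z)$ and powers $T^{\pm m}$, where each $m$ is an integer unknown. Each such power has cost 1.

**Lemma 4.2.** *If a system of equations $w=\pm I$, in words of total cost $K$, has an integer solution, then it has one bounded by $2^{\mathrm{poly}(K)}$.*

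**Proof.** We ignore the signs of matrices. By Euclid's algorithm, a constant matrix of cost $b$ is a product of $O(b)$ matrices $E(a)$, with $\log|a|=O(b)$, and possibly $R$. Also $T^m=E(m)E(0)$ and $RE(a)R=E(-a)$. After cancelling the factors $R$, each equation has the form
$$E(a_1)\cdots E(a_l)=I,$$
where each $a_i$ is a constant or plus or minus an unknown.

Fix a solution. For $l\ge3$, the lower right entry of the product is, up to sign, the continuant of $a_2,\dots,a_{l-1}$. If all of these have absolute value at least 2, so does the continuant. Hence some interior $a_i$ takes one of the values $0,\pm1$. Record this as a linear equation, and shorten the product by
$$E(a)E(0)E(b)=E(a+b),\qquad E(a)E(\pm1)E(b)=E(a\mp1)E(b\mp1).$$
Continue until $l=2$, where the equation says that $a_1=a_2=0$. (A single $E(a)$ is never $I$.)

At every stage each $a_i$ is a sum of distinct original terms and an integer of absolute value $O(K)$. We obtain a solvable integer linear system of size $\mathrm{poly}(K)$, all of whose solutions satisfy the original equations. Such a system has an integer solution of polynomial bit size [Sr86, Chapter 5]. ∎

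**Proof of Theorem 2.3.** Let $V=1+\mathrm{vol}\,M\le Cn$. Fix $\eta=c/V$ so small that Proposition 3.2 applies to manifolds of volume at most $V$ and increases their volume by at most $\delta/2$.

Take the resulting decomposition of $M$. Attach a solid torus to the $i$th boundary torus by an unknown matrix $g_i$. Fix values of the $g_i$ that give $S^3$. They will guide a simplification of this forest of blocks.

At every stage each edge is labeled by a word, together with $g_i$ if the edge ends at the $i$th added solid torus. For the guiding values, every tree represents $S^3$.

Let $e_1,e_2$ denote the framing classes of a torus. Suppose that a solid torus $J$ is attached to a block $B$ by an edge labeled $w$. Its meridian is then $v=we_1$ in the framing of $B$. We allow the following steps, according to the guiding value of $v$.

(a) *$B$ is hyperbolic and $v$ is short.* Record the equation $we_1=\pm v$, with $v$ constant. Replace $B\cup J$ by the decomposition of $B(v)$ from Proposition 3.2, and append its boundary matrices to the adjacent labels.

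(b) *$B=\Pi$ and $v$ is the fiber.* Record $we_1=\pm e_1$. Here $B\cup J$ is a connected sum of two solid tori whose meridians are fibers. Replace it by these two blocks.

(c) *$B=\Pi$ and $v$ meets the fiber once.* Record $we_1=\pm T^me_2$, with a new unknown $m$. Here $B\cup J$ is $T^2\times I$, and its two framings are related by $RT^{\pm m}$. Remove it, and join the two remaining edges with this factor between their labels.

(d) *$B$ is a solid torus.* Since $B\cup J=S^3$, the two meridians meet once. Record $we_1=\pm T^me_2$, with a new unknown $m$, and delete the tree.

*Some step applies to every nonempty tree.* Suppose not, and absorb each solid torus into its neighbor. Each hyperbolic block is then filled along slopes that are not short. Each $\Pi$ is filled along slopes that meet the fiber at least twice. If one closed piece results, it is negatively curved or is Seifert fibered with three exceptional fibers. If several result, they are glued along incompressible tori. In either case the manifold is not $S^3$.

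*The process has polynomial cost.* By Lemma 4.1 and the choice of $\eta$, step (a) lowers the total volume of the hyperbolic blocks by at least $\delta/2$. It therefore occurs at most $2V/\delta$ times. At each occurrence, $B$ has volume at most $V$ and no closed geodesic shorter than $c\eta$. Its framing classes have length at most $CV$. By (H3), the framed manifold $B(v)$ has a triangulation of size $\mathrm{poly}(V)$. It also embeds in $S^3$, so Proposition 3.2 does apply.

Thus each step (a) adds cost $\mathrm{poly}(V)$, *regardless of the cost already accumulated*. Steps (b) and (c) each remove a copy of $\Pi$, and step (d) removes a tree. So the forest is empty after $\mathrm{poly}(n)$ steps. Labels are concatenated but never copied, and a label disappears when its equation is recorded. Hence the recorded equations have total cost $\mathrm{poly}(n)$, and each $g_i$ occurs in exactly one of them.

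*Every solution gives $S^3$.* The description of $B\cup J$ used in a step depends only on the equation recorded there. Reading the steps backward, we see that any solution of all the equations gives a filling of $M$ that is a connected sum of 3-spheres.

*There is a small solution.* Consider first the equations that contain no $g_i$. Each has the form $we_1=\pm ue_1$, where $u$ is constant or $u=T^mE(0)$. For the guiding values, $u^{-1}w$ is $\pm T^{m'}$ or $\pm T^{m'}R$ for some integer $m'$. Impose whichever equation holds, with $m'$ a new unknown. Lemma 4.2 gives small values of the integer unknowns satisfying all these equations. Set any other integer unknowns equal to zero.

If a remaining equation contains two of the $g_i$, it comes from step (d), and we set one of them equal to $I$. Since step (d) is symmetric in $B$ and $J$, we may suppose that each remaining equation reads $w'g_ie_1=\pm ue_1$. It determines the slope $g_ie_1$ as a product of polynomially many small matrices applied to $e_1$. All the slopes are therefore small. ∎

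## 5. Certificates for fillings.

For coprime integers $0<p<q$, let $G(p,q)$ be the layered solid torus whose boundary has two triangles, with edges crossing the meridian $p$, $q$ and $p+q$ times (see [JS03]). Thus $G(1,2)$ is a single tetrahedron with two faces identified. Any other $G(p,q)$ is obtained from the one with crossing numbers $q-p,\ p,\ q$ by layering a tetrahedron over the edge $q-p$. We call these solid tori *plugs*.

A plug has one vertex and is a nested union of smaller plugs. Each edge $e$ is a loop on the boundary of one of them, with winding number $\omega(e)\ge1$. By induction on the layers, the numbers $\omega(e)$ are the edge weights of a normal meridian disc. This disc has a quadrilateral in every tetrahedron.

A *compressed triangulation* of a closed manifold, possibly disconnected, consists of ordinary tetrahedra and plugs, glued along faces. Each plug is specified by $p$ and $q$ in binary. The boundary of a plug may have identifications. When we treat it as a torus, we push it slightly inward. A plug is *unknotted* if this torus compresses to the outside, and *knotted* otherwise.

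An *almost normal* surface is one that is normal except for a single octagon. A normal or almost normal surface is *standard* if it meets each plug $G$ in $j_G$ copies of the meridian disc and $\tau_G$ copies of the vertex-linking disc. Its coordinates are these numbers and its disc coordinates in the ordinary tetrahedra.

Once quadrilateral and octagon types are fixed, the coordinates satisfy a linear system of polynomial bit size. So every standard surface is a sum of *fundamental* standard surfaces, which are connected and have small coordinates, as in [HLP99]. Euler characteristic is additive over this sum. A vertex link cannot be a proper summand of a connected surface.

We use three moves.

(1) Insert a six-tetrahedron collar $T^2\times I$ between a plug and the rest of the triangulation. Alternatively, replace an ordinary tetrahedron, viewed as a flip of the diagonal of a square, by three successive flips.

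(2) Crush along a given standard normal sphere.

(3) Replace a plug by one with a new meridian slope $\sigma$. Exhibit a standard normal sphere with $j=1$ in the new plug, and crush along it.

Slopes with crossing numbers $(1,1,2)$ or $(0,1,1)$ have no plug. For these we use layered solid tori with at most three tetrahedra, each with a fixed normal meridian disc. Any of their tetrahedra that survive move (3) become ordinary.

Crushing leaves a plug intact if $j=0$ and destroys all of it if $j>0$. So each move yields a compressed triangulation.

Let $\mathcal L$ be the class of closed manifolds whose components are connected sums of lens spaces, $S^3$ and $S^1\times S^2$. Let $\mathcal L_0$ be the subclass in which only $S^3$ and $S^1\times S^2$ occur.

**Lemma 5.1.** *Each move can be checked and performed in polynomial time. If its result is in $\mathcal L$, so is the original manifold. If the original manifold is in $\mathcal L_0$, so is the result.*

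**Proof.** The matching equations and the Euler characteristic of a standard surface are linear in its coordinates. The surface is connected exactly when its intersection with the ordinary faces and the plug boundaries is connected. This can be tested in polynomial time by the orbit-counting algorithm of [AHT06].

To crush, we must follow the face pairings through each destroyed plug. In the outer tetrahedron of $G(p,q)\ne G(1,2)$, the quadrilaterals miss the edges of weight $p$. Each outer face is therefore paired with an inner face by the correspondence
$$(p,\ q,\ p+q)\mapsto(p,\ q-p,\ q).$$
The composite of these pairings is computed by Euclid's algorithm with division.

Move (1) does not change the manifold. In move (3), the sphere shows that $\sigma$ bounds a disc outside the plug. So the exterior of the plug is the connected sum of a solid torus and a closed manifold $N'$. Before the replacement, the manifold is the sum of $N'$ and a manifold of Heegaard genus at most one. Afterward it is $N'\#(S^1\times S^2)$. Both assertions now follow from the Crushing Theorem and uniqueness of prime decomposition. ∎

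In the next three lemmas, $N\in\mathcal L_0$ is connected and has a compressed triangulation with at least one plug. Note that $N$ contains no projective plane.

**Lemma 5.2.** *If every plug is knotted, then every normal or almost normal sphere $S$ is standard.*

**Proof.** Consider one of the nested tori in a plug $G$. If $S$ met it in essential curves other than meridians, an innermost such curve on $S$ would give a compressing disc on the outside. So $S$ meets the torus in $j$ meridians and $\tau$ trivial curves, for some $j$ and $\tau$. Its three edges have weights $j\,\omega(e)+2\tau$.

Consecutive tori share two edges with different winding numbers. Hence $j$ and $\tau$ are the same for all the tori in $G$. Edge weights determine the curves in which $S$ meets the boundary of each tetrahedron. Thus $S\cap G$ consists of $j$ meridian discs and $\tau$ vertex-linking discs. ∎

**Lemma 5.3.** *Suppose that every plug is knotted and that there is no nontrivial normal sphere. Then there is a standard almost normal sphere, with small coordinates, that has $j_G>0$ for every plug $G$.*

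**Proof.** The manifold is irreducible, so it is $S^3$.

We recall the normalization of a barrier sphere [JR03, Section 3], [Sc11]. Let $S$ be an almost normal sphere, and let $A$ be either side of it. Alternatively, let $S$ bound a neighborhood of a tree in the 1-skeleton with at least one edge, and let $A$ be the outside. Then $S$ can be normalized within $A$ by two operations. One pushes the surface across a disc bounded by an arc on the surface and a segment of an edge. The other compresses it inside a face or tetrahedron.

The process ends with normal spheres and spheres inside tetrahedra. In our situation the normal spheres are vertex links. So the part of $A$ that has not been swept out lies in balls around vertices and balls inside tetrahedra.

We claim that such an $S$ cannot meet a plug $G$ only in vertex-linking discs, or miss it. Suppose that it does. Let $\Delta$ be the disc farthest from the vertex. Call the parts of the edges of $G$ beyond $\Delta$ *middle segments*. If $S$ misses $G$, use the whole edges. Normalize into the side containing them.

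The balls left at the end contain no middle segment, so at some stage the surface is pushed across one. In particular $\Delta$ exists. Until the first such stage, $\Delta$ is undisturbed. At that stage a middle segment has both ends on a sphere and is parallel into it. Its union with an arc in $\Delta$ is therefore the unknot. But this loop is isotopic to an edge of $G$, which has nonzero winding number in a knotted solid torus and so is knotted. This proves the claim.

Applying the claim to a maximal tree shows that the triangulation has one vertex. By the Rubinstein–Thompson theorem [Th94], [JR03], a one-vertex triangulation of $S^3$ with no nontrivial normal sphere contains an almost normal sphere. It is standard by Lemma 5.2.

Write it as a sum of fundamental standard surfaces. The summands without the octagon are not spheres, so they have $\chi\le0$. The summand with the octagon is therefore a sphere. By the claim, it has $j_G>0$ for every $G$. ∎

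**Lemma 5.4.** *Suppose that a plug $G$ is unknotted and that its boundary is embedded. Then one can perform, with small data, either move (3), or move (2) along a nontrivial sphere disjoint from $G$.*

**Proof.** The exterior of $G$ is a triangulated manifold with compressible boundary. It contains a normal disc $D$ with essential boundary.

Suppose that $D$ meets the torus of some other plug in an essential curve that is not a meridian. Choose such a curve $\sigma$ innermost on $D$. Let $G'$ be its plug and $D'$ the subdisc it bounds. If there is no such curve, put $G'=G$, $D'=D$ and $\sigma=\partial D$.

In the first case, all essential curves of $D$ on $\partial G'$ are parallel, so the interior of $D'$ meets $\partial G'$ only in trivial curves. Since $\sigma$ is not null-homologous in $G'$, the disc $D'$ begins outside $G'$. In both cases, let $P$ be the component of $D'$ outside the plugs that contains $\sigma$. It is planar, and its other boundary curves are meridians or trivial curves.

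Replace $G'$ by the solid torus with meridian $\sigma$, and cap off $P$ with standard discs. We obtain a standard normal sphere with $j_{G'}=1$. The slope $\sigma$ generates the kernel of the map from $H_1\partial G'$ to the first homology of the exterior of $G'$. That group has a presentation of polynomial bit size, so $\sigma$ is small. The new manifold is in $\mathcal L_0$, by the proof of Lemma 5.1.

Some fundamental summand of our sphere has $\chi>0$, and it is a nontrivial sphere with small coordinates. If it has $j_{G'}=1$, it gives move (3). If it has $j_{G'}=0$, its coordinates also describe a nontrivial standard sphere in the original triangulation. That sphere misses $G$, because $P$ has no boundary curve on $G$ except possibly $\sigma$. ∎

**Proof of Theorem 2.4.** By attaching polynomially many tetrahedra, which realize Pachner moves on $\partial M$, we arrange that each boundary torus has two triangles. Attaching solid tori then gives a compressed triangulation of $M(s)$.

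A certificate is a sequence of moves ending in a triangulation without plugs, together with a certificate from [Iv08] or [Sc11] that each final component is $S^3$. The verifier checks these, and checks that $H_1M(s)=0$. If it accepts, then $M(s)$ is a homology sphere in $\mathcal L$ by Lemma 5.1. Hence it is $S^3$.

Conversely, suppose that $M(s)\cong S^3$. Every manifold reached by the moves is in $\mathcal L_0$. While some component contains a plug, we apply to it whichever of the following cases holds.

*Some plug $G$ is unknotted.* Insert a collar, so that $\partial G$ is embedded. Apply Lemma 5.4 repeatedly until some plug is destroyed. A crush disjoint from $G$ takes place in its exterior. By the Crushing Theorem it leaves $\partial G$ embedded and $G$ unknotted, so one collar suffices.

*All plugs are knotted, and there is a nontrivial normal sphere.* The sphere is standard by Lemma 5.2. Some fundamental summand is a nontrivial sphere, and we crush along it.

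*All plugs are knotted, and there is no nontrivial normal sphere.* Take the sphere of Lemma 5.3. Its octagon meets two opposite edges twice. Regard these as the diagonals of a square, and replace the tetrahedron by three flips. Replace the octagon by two triangles in the first new tetrahedron, a quadrilateral in the second, and two triangles in the third. The triangles at the corners extend in the obvious way. The sphere is now normal, and crushing it destroys every plug in the component.

For each plug destroyed, we add a bounded number of ordinary tetrahedra. Every crush that destroys no plug removes an ordinary tetrahedron. Hence the number of moves and the number of ordinary tetrahedra are polynomially bounded. A plug never changes until the move that destroys it, so all the data remain small in terms of the original input.

When no plugs remain, crush along fundamental nontrivial spheres until there are none. Each component is then irreducible and lies in $\mathcal L_0$. It is therefore $S^3$, and it has a certificate of polynomial size. ∎

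**Corollary 5.5.** *Deciding whether a rational surgery diagram, with coefficients written in binary, represents $S^3$ is in NP.*

**Proof.** The link exterior, framed by meridians and longitudes, can be triangulated in polynomial time. Apply Theorem 2.4. ∎

## 6. Application to tangles.

**Definition 6.1.** A *tangle with $k$ holes*, for $k\ge1$, is a properly embedded 1-manifold $t$ in the complement of $k$ disjoint open balls in $S^3$, meeting each boundary sphere in four points. It *embeds* in a link $\ell$ if the balls can be filled with 4-tangles so as to give $\ell$.

A tangle with one hole is a 4-tangle in the sense of [Kr99] and [PSW05]. We present $t$ by a diagram on a sphere with $k$ discs removed. The size of the diagram is the total number of its crossings, holes and components.

**Theorem 6.2.** *Deciding whether a tangle with holes embeds in the unknot is in NP. If a diagram of size $n$ embeds, then it does so with rational tangles whose numerators and denominators are at most $2^{\mathrm{poly}(n)}$ in absolute value.*

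**Proof.** Let $M$ be the 2-fold cover branched over $t$. It is toral. Framed by the lifts of the slopes $0$ and $\infty$, it can be triangulated in polynomial time.

If $t$ embeds in the unknot, then $M$ embeds in the 2-fold branched cover of the unknot, which is $S^3$.

Conversely, suppose that $M$ embeds in $S^3$. By Fox's theorem and Theorem 2.3, $M(s)\cong S^3$ for some small slopes $s$. By the Montesinos construction, $M(s)$ is the 2-fold branched cover of the link obtained by inserting the rational tangles of slopes $s$. By Waldhausen's theorem on involutions of $S^3$ [Wa69], that link is the unknot.

Thus $t$ embeds in the unknot exactly when $M$ embeds in $S^3$, and Theorem 2.2 applies. ∎

**Example 6.3.** Exponentially large slopes are sometimes necessary. The rational tangle with continued fraction $[1,\dots,1]$ has $n$ crossings and fraction $F_{n+1}/F_n$, a quotient of Fibonacci numbers. Closing it with the rational tangle $a/b$ gives the unknot exactly when $|aF_n+bF_{n+1}|=1$. This forces $b\equiv\pm F_{n-2}\pmod{F_n}$, so $|b|\ge F_{n-2}$. Hence Theorems 2.3 and 6.2 cannot be strengthened to a polynomial bound on the slopes themselves.
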